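\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{example}{Example}
\def\R{\mathbb R}
\def\D{\mathbb D}
\def\g{\bar g}
\def\p{\partial}
\def\sA{\mathsf A}
\def\sB{\mathsf B}
\def\sD{\mathsf D}
\def\sN{\mathsf N}
\def\sT{\mathsf T}
\def\sn{\mathsf n}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[The light ray transform in dimension $1+2$]{The light ray transform on arbitrary stationary spacetimes of dimension $1+2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the light ray transform is injective on functions, and injective up to its natural gauge on symmetric tensors of any rank, on every smooth stationary globally hyperbolic spacetime of dimension $1+2$ with a non-compact Cauchy surface. Nothing is assumed about convexity, trapping, conjugate points or analyticity, and the geodesic ray transform of the spatial part may have a kernel. We also show that a tensor vanishing in the past is determined up to gauge, in the whole past of an arbitrarily thin observation tube, by its integrals over the light rays ending in the tube. The main step is unique continuation across null-convex timelike surfaces that move relative to the Killing field. In higher dimensions we obtain a corollary for spacetimes with symmetries.
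\end{abstract}
\maketitle

\section{Introduction}

Let $(\mathcal N,\g)$ be a smooth connected globally hyperbolic Lorentzian manifold of dimension $1+n$. We assume throughout that it is stationary, that is, it carries a complete timelike Killing field. We fix a smooth spacelike Cauchy hypersurface $N$ and use the Killing flow to write $\mathcal N=\R\times N$. The Killing field is then $\p_t$, which we take to be future pointing.

Denote by $\mathcal S^m$ the bundle of symmetric $m$-tensors on $\mathcal N$. The light ray transform of $\alpha\in C_c^\infty(\mathcal N;\mathcal S^m)$ along an affinely parametrized null geodesic $\beta$ is
\[
\mathcal L_\beta\alpha=\int\alpha(\dot\beta(s),\dots,\dot\beta(s))\,ds .
\]
Along maximal null geodesics it vanishes for all tensors
\begin{equation}\label{gauge}
\alpha=\bar d^sT+U\g
\end{equation}
with compactly supported $T$ and $U$ of ranks $m-1$ and $m-2$. Here $\bar d^s$ is the symmetrized covariant derivative and $U\g$ is the symmetrized product. Tensors of negative rank are zero, so for $m=0$ equation \eqref{gauge} reads $\alpha=0$. The question is whether the kernel contains anything else.

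\subsection{The case of complete data}

Feizmohammadi, Ilmavirta and Oksanen \cite{FIO} gave a negative answer under additional geometric hypotheses. Our first result removes all of them when $n=2$.

\begin{theorem}\label{t1}
Let $n=2$, $m\ge0$ and $\alpha\in C_c^\infty(\mathcal N;\mathcal S^m)$.
\begin{itemize}
\item[(i)] Suppose that $N$ is not compact and that $\mathcal L_\beta\alpha=0$ for all maximal null geodesics $\beta$. Then \eqref{gauge} holds with smooth, compactly supported $T$ and $U$.
\item[(ii)] Let $M\subset N$ be a compact surface with non-empty smooth boundary and let $\mathcal M=\R\times M$. Suppose that $\supp\alpha\subset\mathcal M$ and that $\mathcal L_\beta\alpha=0$ for all maximal null geodesics $\beta$ of $\mathcal M$. Then \eqref{gauge} holds with smooth $T$ and $U$ supported in a compact subset of $\mathcal M$.
\end{itemize}
\end{theorem}

Non-compactness cannot be dropped in (i). If $\g=-dt^2+h$ with $(N,h)$ closed, then every function of $t$ with compact support and zero integral lies in the kernel.

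One would like to have Theorem~\ref{t1} for all $n\geq2$. We do not prove this. Our argument uses first integrals that are holomorphic in the direction variable, and we can construct these only for $n=2$. For $n\ge3$ we obtain the following.

\begin{corollary}\label{cor}
Let $n\ge3$. Suppose that $N$ is a union of properly embedded, connected, non-compact surfaces $N'$ such that each $\R\times N'$ is totally geodesic. Then the light ray transform is injective on $C_c^\infty(\mathcal N)$.
\end{corollary}

\subsection{The case of local data}

We deduce Theorem~\ref{t1} from a statement in which the rays are observed only in a tube
\[
\mathcal O=(-\infty,t_1)\times V,
\]
where $V\subset N$ is any non-empty open set and $t_1\le\infty$. We write $I^-(\mathcal O)$ for its chronological past.

\begin{theorem}\label{t2}
Let $n=2$, with $N$ compact or not, and let $\alpha\in C^\infty(\mathcal N;\mathcal S^m)$ vanish for $t<0$. Suppose that $\mathcal L_\beta\alpha=0$ for every past inextendible null geodesic $\beta$ with future endpoint in $\mathcal O$. Then \eqref{gauge} holds in $I^-(\mathcal O)$, with smooth $T$ and $U$ such that $T=0$ in $\mathcal O$ and for $t<0$.
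\end{theorem}

No growth condition and no condition on the spatial support is imposed. The conclusion is optimal, since the rays in question stay in $I^-(\mathcal O)$ and every tensor of the stated form has vanishing data.

\subsection{Previous literature}

For real analytic metrics, support theorems for the light ray transform are due to Stefanov \cite{St}; see also \cite{MST}. For smooth metrics without conjugate points the transform recovers spacelike singularities, but it never recovers timelike ones \cite{LOSU}. The resulting instability is quantified in \cite{BMO}.

In the stationary case, \cite[Theorem 1]{FIO} gives injectivity on functions if the spacetime is analytic without null cut points, or if $n\ge3$ and there is a convex foliation. For static metrics, \cite[Theorem 2]{FIO} treats tensors, assuming solenoidal injectivity of the geodesic ray transform of the spatial part. Oksanen, Paternain and Sarkkinen \cite{OPS} extended this to stationary metrics, assuming non-trapping and solenoidal injectivity of the associated magnetic ray transform. The recent preprint \cite{TT} proves solenoidal injectivity on non-trapping surfaces with strictly convex boundary, even with conjugate points; see also \cite{LG}. Together with \cite{FIO}, this settles the static case over such surfaces.

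These reductions invert a spatial ray transform on the time moments of $\alpha$. They cannot give Theorem~\ref{t1}, because that transform may have a kernel (Example~\ref{ex1}). Moreover, conjugate points can cancel singularities even in the presence of attenuation \cite{HMS}. We instead sweep out the spacetime by timelike surfaces that are almost light cones. This resembles the way global unique continuation for the wave equation is derived from local results such as \cite{Ta}. The new difficulty is a local theorem across surfaces that are transversal to $\p_t$.

Our proof of the local theorem uses fibrewise holomorphic first integrals. This tool comes from Pestov and Uhlmann \cite{PU} and Salo and Uhlmann \cite{SU}. It was adapted to magnetic flows by Ainsworth \cite{Ai}, and interpreted through twistor spaces in \cite{BP}. Lemma~\ref{solve} is a local form of those results. Our use of exponentials of holomorphic functions to suppress unknown terms goes back to Carleman's quenching functions.

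\subsection{Outline of the paper}

Section~\ref{prelim} describes the geometry and the transport equation. In Section~\ref{local} we prove the local theorem, assuming the existence of certain phase functions. These are constructed in Section~\ref{phases}. Section~\ref{global} contains the proofs of the results stated above, and two examples.

\section{Preliminaries}\label{prelim}

From now on $n=2$, except where Corollary~\ref{cor} is concerned.

\subsection{Geometry of stationary spacetimes}

The metric is a positive multiple of
\begin{equation}\label{metric}
-(dt+\omega)^2+h,
\end{equation}
where $h$ is a Riemannian metric on $N$ and $\omega$ is a one-form on $N$ with $|\omega|_h<1$. Multiplying the metric by a function $c>0$ amounts to multiplying $\alpha$ and $T$ by $c^{1-m}$ and changing $U$. For both facts see \cite[Section 2]{FIO}. We therefore assume that $\g$ is given by \eqref{metric}.

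We normalize future pointing null vectors as $\bar v=F\p_t+v$, where $v$ lies in the unit circle bundle $SN$ of $h$ and $F=1-\omega(v)$. The geodesic flow preserves this normalization, and its generator on $\R\times SN$ is $X=F\p_t+G$. Let $z=x+iy$ be an isothermal coordinate, and write
\[
h=e^{2\sigma}|dz|^2,\qquad d\omega=2\Omega\,e^{2\sigma}dx\wedge dy,\qquad v=e^{-\sigma}\mu,\qquad \mu=e^{i\theta}.
\]
Then
\[
G=e^{-\sigma}\big(\mu\p_z+\bar\mu\p_{\bar z}+(\sigma_y\cos\theta-\sigma_x\sin\theta)\p_\theta\big)+2\Omega\,\p_\theta .
\]

Let $\dist(x,x')$ be the non-symmetric distance on $N$ defined by the Randers metric $|v|_h-\omega(v)$. Its geodesics are the projections of the null geodesics, and $(t,x)\in I^-(t',x')$ if and only if $t+\dist(x,x')<t'$. Since $N$ is a Cauchy surface, this metric is forward and backward complete \cite[Section 4]{CJS}. In particular $\dist(\cdot,x')$ is proper and minimizing geodesics exist.

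\subsection{The transport equation and the gauge}\label{modes}

We expand functions as $u=\sum_ku_k\mu^k$, and write $\Pi_{\le j}$, $\Pi_{\geq j}$ for the projections onto the indicated modes. The vector fields $X$ and $G$ change modes by at most one. We say that $u$ has \emph{degree at most $j$} if $u_k=0$ for $|k|>j$. We call $u$ \emph{holomorphic} if $u_k=0$ for $k<0$, and we then identify it with its extension to $\mu\in\overline\D$, the closed unit disc.

Evaluation on $\bar v$ maps $\mathcal S^m$ onto the functions of degree at most $m$, and its kernel is $\g\,\mathcal S^{m-2}$. We denote a tensor and the corresponding function by the same letter, so that $XT=\bar d^sT$. Choosing smooth splittings of these bundle maps, we obtain the following. \emph{If $Xu=\alpha$ and $u$ has degree at most $m-1$ over an open set, then \eqref{gauge} holds there, with $T$ supported in the projection of $\supp u$, and $U$ in the union of this set with $\supp\alpha$.}

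\subsection{Holomorphic solutions}

\begin{lemma}\label{solve}
Let $x_0\in N$ and $m\ge0$. There are a disc $D$ around $x_0$ and constants $k$, $C$ with the following properties.
\begin{itemize}
\item[(i)] If $\Theta\in C_c^\infty(SD)$ has no modes below $-1$, then $Gw=\Theta$ has a holomorphic solution $w\in C^\infty(S\overline D)$ with $\|w\|_{C^2}\le C\|\Theta\|_{C^k}$.
\item[(ii)] If $w\in C_c^\infty(SD)$, then $\|\Pi_{\le-m}w\|_{C^0}\le C\|\Pi_{\le-m-1}Gw\|_{C^k}$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a small disc $D_1$ around $x_0$ on which the flow of $G$ is non-trapping, has no conjugate points, and has strictly convex boundary. For $\Theta$ compactly supported over $D_1$, let $\mathcal I\Theta$ be its integral over the trajectory in $D_1$ through a given point, and let $\mathcal I_-\Theta$ be its integral over the past part of that trajectory. Then $G\mathcal I\Theta=0$ and $G\mathcal I_-\Theta=\Theta$.

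For $\varphi$ with only the modes $j$ and $j+1$, let $\mathcal A_j\varphi$ be the projection of $\mathcal I\varphi$ onto these two modes. By \cite[Section 4]{DPSU} or \cite{FSU}, $\mathcal A_j$ is a $2\times2$ pseudodifferential operator of order $-1$. Its principal symbol at $\xi$ is a positive multiple of
\[
\sum_{\mu\perp\xi}\begin{pmatrix}1&\mu\\ \bar\mu&1\end{pmatrix}=2I .
\]
Thus $\mathcal A_j$ has a properly supported parametrix of order $1$. The smoothing remainders have $L^2$ norm less than $1/2$ after they are cut off on both sides to a small neighbourhood of $x_0$. Hence, if $D$ is small, two things hold. First, $\|\varphi\|_{H^s}\le C_s\|\mathcal A_j\varphi\|_{H^{s+1}}$ for $\varphi$ supported over $D$ and $s\geq0$, the last norm being taken on a fixed compact set. Second, the equation $\mathcal A_j\varphi=\psi$ can be solved on $D$ with the loss of one derivative, by a $\varphi$ supported in a fixed compact subset of $D_1$.

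For (i), take $j=-2$ and choose $\varphi$ so that $w_1=\mathcal I_-\Theta-\mathcal I\varphi$ has no modes $-2$ and $-1$ over $D$. Set $w=\Pi_{\ge0}w_1$. Then $Gw$ has only modes $\ge-1$, and $G(w_1-w)$ has only modes $\le-2$. Their sum is $\Theta$, so $Gw=\Theta$.

For (ii), put $\Theta=\Pi_{\le-m-1}Gw$. Then $G\Pi_{\le-m}w=\Theta+\varphi$, where $\varphi$ has only the modes $-m$ and $-m+1$. Since $w$ is compactly supported, $\mathcal I\varphi=-\mathcal I\Theta$, which gives $\|\varphi\|_{C^0}\le C\|\Theta\|_{C^k}$. Finally, $\Pi_{\le-m}w=\mathcal I_-(\Theta+\varphi)$.
\end{proof}

\section{Unique continuation across moving surfaces}\label{local}

\begin{theorem}\label{t3}
Let $\phi$ be smooth and real near $p_0\in\mathcal N$. Suppose that at $p_0$ we have $\phi=0$ and $\p_t\phi>0$, that $d\phi$ is spacelike there, and that $X^2\phi<0$ in the two null directions in which $X\phi=0$. Let $u$ be a smooth function on $\R\times SN$ over a neighbourhood of $p_0$. If $Xu$ has degree at most $m$ and $u=0$ where $\phi<0$, then $u$ has degree at most $m-1$ near $p_0$.
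\end{theorem}

\subsection{Normal coordinates and phase functions}

We call the coordinates $(t,z)$ \emph{normal} at a point if that point is the origin and
\[
\sigma=O(|z|^2),\qquad \omega=\Omega(x\,dy-y\,dx)+O(|z|^2),
\]
where $\Omega$ now stands for its value at the origin. Such coordinates are obtained by a holomorphic quadratic change of $z$ and by adding a quadratic polynomial in $x,y$ to $t$. They can be chosen to depend smoothly on the centre. In these coordinates
\begin{equation}\label{X}
\begin{split}
X={}&\big(1-\Omega\im(\bar z\mu)+O(|z|^2)\big)\p_t\\
&+\big(1+O(|z|^2)\big)(\mu\p_z+\bar\mu\p_{\bar z})+\big(2\Omega+O(|z|)\big)\p_\theta .
\end{split}
\end{equation}
Given $\sn>1$, $\kappa\in\R$, $R>1$ and a small $\delta>0$, we set
\begin{gather*}
\psi=t-\sn(x+\Omega ty)+\kappa(t^2-|z|^2),\\
\mathcal B=\{|t|\le R\delta,\ |z|\le R\delta\},\qquad \Sigma=\mathcal B\cap\{|\psi|\le\delta^3\}.
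\end{gather*}
The null directions tangent to $\{\psi=0\}$ at the origin are the two unit complex numbers $\mu_\pm$ with $\sn\re\mu_\pm=1$.

A \emph{holomorphic integral} is a smooth function $H$ on $\mathcal B\times\overline\D$ that is holomorphic in $\mu$ and satisfies $XH=0$ for $|\mu|=1$.

\begin{lemma}\label{phase}
Fix $\sn,\kappa,R$. The following holds for all small $\delta$, uniformly for centres near $p_0$. There is a holomorphic integral $\sT$ with $\p_t\sT=1$. Moreover, for each $\mu_0\in\D$ there are holomorphic integrals $H$ and $\tilde H$ such that, with $\rho=1-|\mu_0|$:
\begin{itemize}
\item[(i)] $H$ is a polynomial of degree at most two in $t$, $\p_t\tilde H=-1$, and $H=\tilde H=-t$ on the line $\{z=0,\ \mu=\mu_0\}$;
\item[(ii)] $\re H\le\delta^2/2-c(1-|\mu|)/\rho$ on $\Sigma\times\overline\D$;
\item[(iii)] $\re\tilde H\le C-c(1-|\mu|)/\rho$ on $\mathcal B\times\overline\D$;
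\item[(iv)] $H$ is smooth in $\mu_0$, and every derivative in $(t,z,\mu)$ of $H$, $\tilde H$ and $\p_{\bar\mu_0}H$ is $O(\rho^{-2})$.
\end{itemize}
The constants $c,C>0$ and those in (iv) may depend on $\delta$, but not on $\mu_0$.
\end{lemma}

\subsection{Proof of Theorem~\ref{t3}}

\emph{Step 1: a cutoff.} Take normal coordinates at $p_0$. After scaling $\phi$ and rotating $z$ we have $d\phi=dt-\sn\,dx$ at the origin, with $\sn>1$. By \eqref{X}, the null geodesic leaving the origin in the direction $\mu$ is
\[
t=s+O(s^3),\qquad z=s\mu(1+i\Omega s)+O(s^3),
\]
and along it $\psi=s(1-\sn\re\mu)+O(s^3)$. Hence the quadratic part of $\psi-\phi$ is positive on the two vectors $(1,\mu_\pm)$, which span $\ker d\phi$. We choose $\kappa$ so that these vectors are orthogonal for this quadratic form. The form is then positive definite on $\ker d\phi$. It follows that, near the origin and for some $c_0>0$,
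\begin{equation}\label{convex}
\psi\ge c_0(t^2+|z|^2)\quad\text{where }\phi\ge0 .
\end{equation}
Fix $R>1$ with $c_0R^2\ge100$, and then fix a small $\delta$.

Let $p_1=(t',z')$ be any point with $|t'|,|z'|\le\delta^3$. We shall show that $u_k(p_1)=0$ for $k\le-m$. Applying this also to $\bar u$ proves the theorem.

Pass to normal coordinates centred at $(t'+\delta^2,z')$, and define $\psi$, $\mathcal B$, $\Sigma$ in these coordinates with the same $\sn,\kappa,R$. Now $p_1=(-\delta^2,0)$. On $\mathcal B$ the new $\psi$ equals the old one minus $\delta^2$, up to $O(\delta^3)$. By \eqref{convex}, the part of $\supp u$ over $\mathcal B\cap\{\psi\le\delta^3\}$ lies over $\frac12\mathcal B$. Let $\chi$ be a smooth function of $\psi$ that equals $1$ for $\psi\le-\delta^3$ and $0$ for $\psi\ge\delta^3$. Then $\chi u$, restricted to $\mathcal B$, is compactly supported in the interior of $\mathcal B$. Moreover $\chi(p_1)=1$, and
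\[
X(\chi u)=\chi Xu+r,\qquad r=(X\chi)u\ \text{ is supported over }\Sigma .
\]
In the rest of this proof constants may depend on $\delta$ and $u$.

\emph{Step 2: the basic estimate.} Let $0<\rho\le1$. Let $H$ be a holomorphic integral whose derivatives are $O(\rho^{-2})$ and which satisfies
\[
\re H\le A-c(1-|\mu|)/\rho\quad\text{on }\Sigma\times\overline\D .
\]
Let $P(t,\mu)$ be a polynomial of degree at most two in $t$, whose coefficients are holomorphic in $\D$, continuous on $\overline\D$ and bounded by $\|P\|$. We claim that for all $\lambda\ge1$ and all $l\geq0$,
\begin{equation}\label{basic}
\Big|\oint_{|\mu|=1}\int P\,\mu^{m-1}\big(e^{\lambda H}\chi u\big)\big|_{z=0}\,dt\,d\mu\Big|\le C_l\,\lambda^ke^{\lambda A}\rho^l\,\|P\|,
\end{equation}
where $k$ is as in Lemma~\ref{solve}.

For $a=0,1,2$ put $\Gamma=\sT^ae^{\lambda H}$ and $w=\int\Gamma\chi u\,dt$. Since $X\Gamma=0$ and $F$ does not depend on $t$, we have $Gw=\int\Gamma X(\chi u)\,dt$. The function $\Gamma\chi Xu$ has no modes below $-m$. Hence
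\[
\Pi_{\le-m-1}Gw=\Pi_{\le-m-1}\int\Gamma r\,dt .
\]
Each derivative of $\Gamma r$ of order at most $k$ is a sum of products $\Gamma'r'$. Here $r'$ is a derivative of $r$, and $\Gamma'$ is holomorphic with
\[
|\Gamma'|\le C\lambda^k\rho^{-2k}e^{\lambda A}e^{-c(1-|\mu|)/\rho}\quad\text{on }\Sigma\times\overline\D .
\]
Cauchy's estimate on the circle $|\mu|=1-1/(j+2)$ bounds the $j$th Taylor coefficient of $\Gamma'$ by $C_l\lambda^ke^{\lambda A}\rho^l(j+2)^{l+2k}$. This coefficient enters $\Pi_{\le-m-1}(\Gamma'r')$ only through the modes of $r'$ below $-j$, whose sum decays faster than any power of $j$. Lemma~\ref{solve}(ii) now gives
\[
\|\Pi_{\le-m}w\|_{C^0}\le C_l\lambda^ke^{\lambda A}\rho^l .
\]
On $z=0$ we can write $P=\sum_aP_a(\mu)\sT^a$ with holomorphic $P_a$ bounded by $C\|P\|$. Only $\Pi_{\le-m}w$ contributes to $\oint P_a\mu^{m-1}w\,d\mu$, and \eqref{basic} follows.

\emph{Step 3: an almost holomorphic function.} Fix $\lambda\ge1$. With $H$ from Lemma~\ref{phase}, which depends on $\mu_0\in\D$, define
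\[
\mathcal U(\mu_0)=\frac1{2\pi i}\oint_{|\mu|=1}\int\frac{\mu^{m-1}}{\mu-\mu_0}\big(e^{\lambda H}\chi u\big)\big|_{z=0}\,dt\,d\mu .
\]
We differentiate the identity $H(t,0,\mu_0)=-t$ with respect to $\bar\mu_0$. As $H$ is holomorphic in $\mu$, this shows that $\p_{\bar\mu_0}H$ vanishes on the line $\{z=0,\mu=\mu_0\}$. So \eqref{basic} applies with $P=\lambda\,\p_{\bar\mu_0}H|_{z=0}/(\mu-\mu_0)$, for which $\|P\|\le C\lambda\rho^{-2}$. Taking $l=2$ we get
\begin{equation}\label{dbar}
|\p_{\bar\mu_0}\mathcal U|\le C\lambda^{k+1}e^{\lambda\delta^2/2}\quad\text{in }\D,
\end{equation}
with $C$ independent of $\lambda$.

\emph{Step 4: boundary values.} Write
\[
\mu^{m-1}\int e^{-\lambda t}(\chi u)|_{z=0}\,dt=\sum_jc_j\mu^j .
\]
We claim that, for fixed $\lambda$, the function $\mathcal U$ extends continuously to $\overline\D$ with these boundary values.

Replace $H$ by $(1-s)H+s\tilde H$ in the definition of $\mathcal U$, where $0\le s\le1$. The derivative in $s$ is of the form \eqref{basic} with $P=\lambda(\tilde H-H)|_{z=0}/(\mu-\mu_0)$, so it is $O(\rho)$. We may therefore use $\tilde H$ in place of $H$. On $z=0$ we have $e^{\lambda\tilde H}=e^{-\lambda t}\gamma(\mu)$, where $\gamma=\sum\gamma_j\mu^j$ is holomorphic and
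\[
\gamma(\mu_0)=1,\qquad|\gamma|\le Ce^{-c(1-|\mu|)/\rho}.
\]
In particular each $\gamma_j$ tends to zero as $\rho\to0$. The Cauchy integral of $\mu^j\gamma$ at $\mu_0$ equals $\mu_0^j$ if $j\ge0$. If $j<0$, it is the value at $\mu_0$ of the holomorphic function $\mu^j\big(\gamma-\sum_{a<|j|}\gamma_a\mu^a\big)$. This value is bounded by $C(1+|j|)$, and for fixed $j$ it is $\mu_0^j+o(1)$ as $\rho\to0$. The $c_j$ decay rapidly, so the claim follows by dominated convergence.

\emph{Step 5: conclusion.} We apply Stokes' theorem to $\mu_0^j\,\mathcal U\,d\mu_0$ for $j\ge0$. By \eqref{dbar} and Step 4, the function $f(t)=(\chi u_{-m-j})(t,0)$ satisfies
\[
\Big|\int e^{-\lambda t}f(t)\,dt\Big|\le C\lambda^{k+1}e^{\lambda\delta^2/2},\qquad\lambda\ge1 .
\]
Consider the entire function $\int_{t<-\delta^2/2}e^{-\lambda(t+\delta^2/2)}f(t)\,dt$ of $\lambda$. It has exponential type, is bounded for $\re\lambda\le0$, and is polynomially bounded on the positive axis. By the Phragm\'en--Lindel\"of theorem it is a polynomial. It tends to zero along the imaginary axis, so it vanishes. Hence $f(t)=0$ for $t<-\delta^2/2$, and in particular $u_{-m-j}(p_1)=0$.\qed

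\section{Construction of the phase functions}\label{phases}

In this section we prove Lemma~\ref{phase}. Constants are independent of $\delta$, $\mu_0$ and the centre, unless we say otherwise. The idea is to find two first integrals that are nearly real over $\{\psi=0\}$, each with a simple pole near one of the directions $\mu_\pm$. We push the poles slightly out of the disc and obtain $H$, up to small corrections, as $i$ times a real polynomial in these integrals.

\subsection{Three holomorphic integrals}

Since $X\re(\bar z\mu)=1+O(\delta)$, each trajectory through $\mathcal B$ crosses the section $\{\re(\bar z\mu)=0\}$ exactly once while $|z|\le3R\delta$. We write the crossing point as
\[
t=\tau,\qquad z=ibe^{i\vartheta},\qquad\mu=e^{i\vartheta}.
\]
Then $\tau,b,\vartheta$ are real first integrals on $\mathcal B\times\p\D$, and $\tau$, $b$ and $\vartheta-\theta$ are $O(\delta)$. Consider the polynomials
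\begin{gather*}
\sT_0=t-\bar z\mu+\tfrac{i\Omega}2(|z|^2+\bar z^2\mu^2),\\
\sB_0=\tfrac1{2i}(z-\bar z\mu^2)+\Omega\bar z^2\mu^3,\qquad\sA_0=\mu-2i\Omega z .
\end{gather*}

\begin{lemma}\label{three}
Let $\vartheta_0\in\R$ and $E=b^2+\delta^2|e^{i\vartheta}-e^{i\vartheta_0}|^2$. There are holomorphic integrals $\sT,\sB,\sA$ such that $\sT-t$, $\sB$ and $\sA$ do not depend on $t$, and on $\mathcal B\times\p\D$
\begin{align*}
\sT&=\tau+ib+O(\delta E)=\sT_0+O(\delta^3),\\
\sB&=e^{i\vartheta}(b-\Omega b^2)+O(\delta E)=\sB_0+O(\delta^3),\\
\sA&=e^{i\vartheta}(1+2\Omega b)+O(E)=\sA_0+O(\delta^2).
\end{align*}
For $z=0$ and $|\mu|\le1$ we have $(\sT,\sB,\sA)=(t,0,\mu)+O(\delta^{10}|\mu-e^{i\vartheta_0}|)$. For fixed $\delta$, all derivatives are bounded uniformly in $\vartheta_0$.
\end{lemma}

\begin{proof}
By \eqref{X}, $X\sT_0$ and $X\sB_0$ are $O(|z|^2)$, and $X\sA_0=O(|z|)$. On the section, the three polynomials equal $\tau+ib$, $e^{i\vartheta}(b-\Omega b^2)$ and $e^{i\vartheta}(1+2\Omega b)$.

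Let $\Theta$ be a homogeneous polynomial in $z,\bar z$ with coefficients in $\mu^{-1}\mathbb C[\mu]$. The equation $(\mu\p_z+\mu^{-1}\p_{\bar z})w=\Theta$ is solved by the finite sum
\[
w=\sum_j(-\mu^2I\p_z)^jI(\mu\Theta),
\]
where $I$ is integration in $\bar z$. This solution has coefficients in $\mathbb C[\mu]$. We can thus add terms of degree at least $3$ in $z,\bar z$ to $\sT_0$ and $\sB_0$, and of degree at least $2$ to $\sA_0$, so that the resulting polynomials are annihilated by $X$ up to $O(|z|^{k+10})$. We multiply these errors by a cutoff at scale $\delta$ that equals one for $|z|\le3R\delta$, and remove them by Lemma~\ref{solve}(i). This gives exact integrals that differ from the polynomials by $O(\delta^{10})$ in $C^2$.

On the section these differences are functions of $(\vartheta,b)$. The differentials of $\sA$ and $\sB$ at $(\vartheta_0,0)$ are uniformly linearly independent. So we may subtract from each integral a linear combination of $1,\sA,\sB$, with coefficients $O(\delta^{10})$, after which each difference and its differential vanish at $(\vartheta_0,0)$. The estimates on $\mathcal B\times\p\D$ follow, since first integrals are determined by their values on the section. The estimate at $z=0$ follows from the maximum principle for the $\mu$-derivative.
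\end{proof}

\subsection{One tangent direction}

Put $L=\delta^{-5/4}$ and $p_\pm=\sn\bar\mu_\pm$, so that $\re p_\pm=1$. Given $\mu_0\in\D$, choose unit complex numbers $\mu_\pm^*$ with
\[
|\mu^*_\pm-\mu_\pm|\le4/L,\qquad r_\pm:=|\mu_\pm^*-\mu_0|\ge3/L ,
\]
and set
\[
\ell_\pm=i\,\frac{\mu^*_\pm+\mu_0}{\mu^*_\pm-\mu_0}-\im p_\pm,\qquad\eta_\pm=\im\ell_\pm=\frac{1-|\mu_0|^2}{r_\pm^2}.
\]
In the next lemma we fix a sign and omit it from $\ell$, $\eta$, $r$ and $\mu^*$.

\begin{lemma}\label{one}
There are holomorphic integrals $Z_2$, $Z_1$, $Q$, of degrees at most $2$, $1$, $0$ in $t$, with the following properties.
\begin{itemize}
\item[(a)] On $\Sigma\times\p\D$,
\[
|\im Z_2|\le C\delta^{1/4}\re Q,\qquad|\im Z_1|\le C\delta^{-5/8}\re Q,\qquad|Z_1|\le C\delta^{3/4}.
\]
\item[(b)] On $\mathcal B\times\overline\D$ we have $\re Q\ge c\delta^2(1-|\mu|)$.
\item[(c)] On the line $\{z=0,\mu=\mu_0\}$,
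\[
Z_2=\ell t+\nu t^2+O(\delta^7\eta),\qquad Z_1=\ell t+O(\delta^7\eta),\qquad Q=O(\delta^2\eta),
\]
where $|\nu|\le C/r$ and $|\im\nu|\le C\eta$. The error terms are polynomials in $t$ whose coefficients have the indicated size.
\end{itemize}
For fixed $\delta$, all derivatives of $Z_2,Z_1,Q$ are bounded uniformly in $\mu_0$.
\end{lemma}

\begin{proof}
We multiply $z$ and $\mu$ by $\overline{\mu^*}$. This preserves \eqref{X} and makes $\mu^*=1$. Let $q(\zeta)=i(1+\zeta)/(1-\zeta)$, write $q(\mu_0)=a+i\eta$, and put $L_1=(1+a^2)^{1/2}$. Then $L_1\le L$ and $\eta\le L$. We use the integrals of Lemma~\ref{three}, with $\vartheta_0$ defined by $q(e^{i\vartheta_0})=a$. Until Step 5 all estimates are on $\mathcal B\times\p\D$.

\emph{Step 1: the numerators.} Let $\gamma=\gamma_1+i\Omega$, where the real number $\gamma_1$ is determined by $\re(p_\pm\bar\gamma)=-2\kappa$. Set
\[
\sD=\sA+(i\gamma_1-2\Omega)\sB,\qquad\varphi=\vartheta+\gamma_1b,\qquad d=|1-e^{i\varphi}|+1/L .
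\]
By Lemma~\ref{three},
\begin{equation}\label{DB}
\sD=e^{i\varphi}+O(E),\qquad\sB=e^{i\varphi}(b-i\bar\gamma b^2)+O(\delta E).
\end{equation}
Let $p_1(w)=p_\pm w$ and $p_2(w)=p_\pm(w+\gamma w^2/2)$, and let $p_j^*$ be the polynomials with the conjugate coefficients. Define
\[
\sN_j=p_j(\sT)+\sD\,p_j^*(\sT)-2i\sB\,(p_j^*)'(\sT),\qquad P_j=p_j(\tau+ib).
\]
For $w=\tau+ib$ we have
\[
\overline{P_j}=p_j^*(w-2ib)=p_j^*(w)-2ib(p_j^*)'(w)-2b^2(p_j^*)'' ,
\]
and $(p_2^*)''=\bar\gamma(p_2^*)'(w)+O(\delta)$. Together with \eqref{DB} this yields
\begin{equation}\label{N}
\sN_2=P_2+e^{i\varphi}\overline{P_2}+O(\delta E),\qquad\sN_1=P_1+e^{i\varphi}\overline{P_1}+O(E).
\end{equation}

\emph{Step 2: the numerators over $\Sigma$.} As a function of $\mu$, the polynomial $\sA_0+(i\gamma_1-2\Omega)\sB_0$ is $\mu+O(\delta)$ in $C^1$. It equals $1+O(\delta^2)$ at $\mu_1=1+i(2\Omega x-\gamma_1y)$. So \eqref{DB} gives $|\mu-\mu_1|\le Cd$, and therefore
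\[
\tau+ib=\sT_0|_{\mu=\mu_1}+O(\delta d)=t-\bar z-i\bar z(\Omega x-\gamma_1y)+O(\delta d).
\]
Using $\bar z+2iy=z$ and $\bar z-2x=-z$, we find
\[
P_2/p_\pm=(1+\gamma_1t)(t-\bar z-i\Omega t\bar z)-\tfrac12\bar\gamma(t^2-|z|^2)+O(\delta d).
\]
In the unrotated coordinates $p_\pm\bar z$ becomes $p_\pm\mu^*\bar z=\sn\bar z+O(\delta/L)$. By the choice of $\gamma_1$ we obtain
\[
\re P_2=(1+\gamma_1t)\psi+O(\delta d).
\]
Also $P_2=O(\delta)$, $P_1-P_2=O(\delta^2)$ and $d\ge\delta^{5/4}$. Hence, over $\Sigma$,
\begin{equation}\label{small}
|P_2+e^{i\varphi}\overline{P_2}|\le C\delta d,\qquad|P_1+e^{i\varphi}\overline{P_1}|\le C\delta^{3/4}d .
\end{equation}

\emph{Step 3: the function $Q$.} For $\Lambda\in\{L_1,L\}$ let
\[
g_\Lambda(\zeta)=\frac{q(\zeta)-a}{q(\zeta)-a+i\Lambda},\qquad\Phi(\zeta)=\frac{i\,(1-g_L(\zeta)^2)}{1-\zeta}.
\]
The function $D_\Lambda=(1-\zeta)(q-a+i\Lambda)$ is affine in $\zeta$ with slope $O(\Lambda)$, and has no zero in $\overline\D$. Since $|a|\le\Lambda$, we have $|D_\Lambda|\asymp1+\Lambda|1-\zeta|$ on the unit circle. As $L\delta^2\to0$, the same holds within distance $C\delta^2$ of the circle. Moreover
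\[
g_\Lambda=1-\frac{i\Lambda(1-\zeta)}{D_\Lambda},\qquad g_\Lambda'=-\frac{2\Lambda}{D_\Lambda^2},\qquad\Phi=-\frac{L(1+g_L)}{D_L}.
\]
It follows that
\begin{equation}\label{rat}
|\Phi|\le C/d,\qquad|\Phi'|+\Lambda|g_\Lambda'|\le C/d^2\qquad\text{for }|\zeta-e^{i\varphi}|\le C\delta^2 .
\end{equation}
By \eqref{DB} and the maximum principle, $|\sD|\le1+C\delta^2$ on $\mathcal B\times\overline\D$. So $g_\Lambda(\sD)$ and $\Phi(\sD)$ are holomorphic integrals.

Put $s=q(e^{i\varphi})-a$, which is real, and
\[
J_\Lambda=\re g_\Lambda(e^{i\varphi})=\frac{s^2}{s^2+\Lambda^2},\qquad W=L_1b^2+\delta^2(L_1J_{L_1}+LJ_L).
\]
We claim that
\begin{equation}\label{W}
L_1E\le CW,\qquad E/d\le CL^{1/2}W .
\end{equation}
The first bound follows from $|\varphi-\vartheta|\le C|b|$ and
\begin{equation}\label{chord}
|e^{i\varphi}-e^{i\vartheta_0}|^2=\frac{4s^2}{(1+a^2)(1+(a+s)^2)}\le CJ_{L_1}.
\end{equation}
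For the second, note that $1/d\le C\min(L_1+|s|,L)$. If $|s|\le L_1$, the first bound suffices. Otherwise $J_{L_1}\ge1/2$, and $s_1=\min(|s|,L)$ satisfies
\[
s_1\le L^{1/2}(1+s_1^2/L)\le2L^{1/2}(L_1J_{L_1}+LJ_L).
\]
As $E\le C\delta^2$, the claim follows.

With a large constant $C_0$, define
\[
Q=L_1e^{-2i\vartheta_0}\sB^2+C_0\delta^2\big(L_1g_{L_1}(\sD)+Lg_L(\sD)\big).
\]
We have $\sB^2=e^{2i\vartheta}b^2+O(\delta E)$. So, by \eqref{W} and \eqref{chord}, the first term has real part at least $L_1b^2-C\delta^2L_1J_{L_1}-C\delta W$. By \eqref{DB}, \eqref{rat} and \eqref{W}, replacing $\sD$ by $e^{i\varphi}$ in the second term causes an error of at most
\[
CC_0\delta^2E/d^2\le CC_0\delta^2L^{3/2}W=CC_0\delta^{1/8}W .
\]
Choosing first $C_0$ large and then $\delta$ small, we get $\re Q\ge W/2$. In particular $\re Q\geq0$, and its mean over each circle is at least $c\delta^2$. Harnack's inequality gives (b).

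\emph{Step 4: proof of (a).} The number $g_L(\mu_0)=\eta/(\eta+L)$ is real and lies in $(0,1/2]$. We define
\[
Z_j=\frac{\sN_j\,\Phi(\sD)}{1-g_L(\mu_0)^2}.
\]
The real denominator lies in $[3/4,1]$ and plays no role in (a). We work over $\Sigma$. By \eqref{N}, \eqref{small} and \eqref{rat} we have $|Z_1|\le C\delta^{3/4}$. By the same estimates and \eqref{DB}, the function $\sN_j\Phi(\sD)$ differs from
\begin{equation}\label{ideal}
\frac{i(P_j+e^{i\varphi}\overline{P_j})}{1-e^{i\varphi}}\,\big(1-g_L(e^{i\varphi})^2\big)
\end{equation}
by at most $C\delta E/d$ if $j=2$, and by at most $CE/d$ if $j=1$. By \eqref{W} these errors are at most $C\delta^{3/8}W$ and $C\delta^{-5/8}W$.

The first factor in \eqref{ideal} equals $q(e^{i\varphi})\re P_j-\im P_j$, so it is real. By \eqref{small} it is bounded by $C\delta(1+|s|/L)$ if $j=2$, and by $C\delta^{3/4}(1+|s|/L)$ if $j=1$. On the other hand,
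\[
(1+|s|/L)\,|\im g_L(e^{i\varphi})^2|=(1+|s|/L)\,\frac{2J_LL|s|}{s^2+L^2}\le CJ_L\le C\delta^{-3/4}W .
\]
So the imaginary part of \eqref{ideal} is at most $C\delta^{1/4}W$ if $j=2$, and $CW$ if $j=1$. This proves (a).

\emph{Step 5: proof of (c).} We have $|\mu_0-e^{i\vartheta_0}|\le\min(2\eta,2)$. So, on the line, Lemma~\ref{three} gives
\[
(\sT,\sB,\sD)=(t,0,\mu_0)+O(\delta^{10}\min(\eta,1)).
\]
By \eqref{rat} and the maximum principle, $\Phi$, $\Phi'$ and $\Lambda g_\Lambda'$ are $O(L^2)$ for $|\zeta|\le1+C\delta^2$. Hence, for real $t$,
\[
Z_j=q(\mu_0)\re p_j(t)-\im p_j(t)+O(\delta^7\eta).
\]
This has the stated form, because $\re p_\pm=1$ and $|q(\mu_0)|\le2/r$. Finally, $\Lambda g_\Lambda(\mu_0)=\Lambda\eta/(\eta+\Lambda)\le\eta$ gives the bound for $Q$.

The bounds on derivatives hold because all poles stay at distance at least $c/L$ from the range of $\sD$.
\end{proof}

\subsection{Proof of Lemma~\ref{phase}}

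We first fix $\mu_0$. Let $\Delta=\im(\bar\ell_+\ell_-)$. The product $r_+^2r_-^2\Delta$ is a polynomial in $\mu_0,\bar\mu_0$ that vanishes on the unit circle, and its coefficients depend continuously on $\mu_\pm^*$. If $\mu^*_\pm=\mu_\pm$, then $\ell_\pm=i\sn(1+\mu_\pm\mu_0)/(\mu_\pm-\mu_0)$, and since $\mu_-=\bar\mu_+$,
\[
r_+^2r_-^2\Delta=\sn^2\im(\mu_+^2)\,(1-|\mu_0|^4).
\]
Here $\im(\mu_+^2)\ne0$, because $0<\re\mu_+<1$. Dividing by $1-|\mu_0|^2$ and using continuity, we get $|\Delta|\asymp\rho/(r_+r_-)^2$ for small $\delta$. We also have $\eta_\pm\asymp\rho/r_\pm^2$, $|\ell_\pm|\le C/r_\pm$ and $\min\eta_\pm\asymp\rho$.

By Cramer's rule there are real numbers $\xi_\pm$, $\xi'_\pm$ with
\[
\sum_\pm\xi_\pm\ell_\pm=i,\qquad\sum_\pm\xi'_\pm\ell_\pm=1,\qquad|\xi_\pm|\le\frac C{\eta_\pm},\qquad|\xi'_\pm|\le\frac{C\rho}{\eta_\pm}.
\]
Using Lemma~\ref{one} for both signs, set
\begin{gather*}
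Y_j=\sum_\pm\xi_\pm Z_{j,\pm},\qquad S=\sum_\pm\xi'_\pm Z_{1,\pm},\\
Q=\sum_\pm Q_\pm/\eta_\pm,\qquad\nu=\sum_\pm\xi_\pm\nu_\pm .
\end{gather*}
Then $|\re\nu|\le C/\rho$ and $|\im\nu|\le C$. Moreover $\re Q\ge c\delta^2(1-|\mu|)/\rho$ on $\mathcal B\times\overline\D$, and $Q(0,\mu_0)=O(\delta^2)$. Define
\[
H_1=i\big(Y_2-(\re\nu)S^2-(\im\nu)SY_1\big).
\]
On the line $\{z=0,\mu=\mu_0\}$ we have
\[
Y_2=it+\nu t^2+O(\delta^7),\qquad Y_1=it+O(\delta^7),\qquad S=t+O(\delta^7\rho).
\]
Hence $H_1=-t+O(\delta^7)$ there. On $\Sigma\times\p\D$, Lemma~\ref{one}(a) gives $|\im Y_2|\le C\delta^{1/4}\re Q$ and
\[
|S|+\rho|Y_1|\le C\delta^{3/4},\qquad|\im S|+\rho|\im Y_1|\le C\rho\,\delta^{-5/8}\re Q .
\]
It follows that $|\re H_1|\le C\delta^{1/8}\re Q$ on $\Sigma\times\p\D$. By the maximum principle the same holds on $\Sigma\times\overline\D$.

Fix one integral $\sT$ from Lemma~\ref{three} and write $\sT_{\mu_0}=\sT-\sT(0,0,\mu_0)$. This function is $O(\delta)$ on $\mathcal B\times\overline\D$ and equals $t$ on the line. Let
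\[
H=H_1-\delta^{1/9}Q-P(\sT_{\mu_0}),\qquad\tilde H=-\sT_{\mu_0}-Q+Q(0,\mu_0),
\]
where $P$ is the quadratic polynomial for which $H=-t$ on the line. The coefficients of $P$ are $O(\delta^{19/9})$. So, for small $\delta$,
\[
\re H\le C\delta^{19/9}-\tfrac12\delta^{1/9}\re Q\le\delta^2/4-c\,\delta^{19/9}(1-|\mu|)/\rho\quad\text{on }\Sigma\times\overline\D .
\]
Thus (i)--(iii) hold. For fixed $\delta$, all derivatives of $H$ and $\tilde H$ are $O(1/\rho)$.

It remains to make $H$ smooth in $\mu_0$. For $|\mu_1-\mu_0|<c_\delta\rho$ replace $H$ by
\[
H-P_{\mu_1}(\sT_{\mu_1}),\qquad\text{where }P_{\mu_1}(t)=H(t,0,\mu_1)+t .
\]
This function is smooth in $\mu_1$ and equals $-t$ on the line through $\mu_1$. If $c_\delta$ is small, it differs from $H$ by at most $\delta^2/4$, so it satisfies (ii). Properties (i) and (ii) are preserved by convex combinations. We glue these local families with a Whitney partition of unity on $\D$, whose first derivatives are $O(1/\rho)$ for fixed $\delta$. This gives (iv).\qed

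\section{Proofs of the main results}\label{global}

\subsection{Proof of Theorem~\ref{t2}}

Let $u$ be the function on $\R\times SN$ obtained by integrating $\alpha$ over the past part of each trajectory. Every trajectory enters $\{t<0\}$ in the past, so $u$ is smooth. We have $Xu=\alpha$, and $u=0$ over $\mathcal O$ and over $\{t<0\}$. Let $u'$ be the part of $u$ with modes $|k|\ge m$. Then $Xu'$ has degree at most $m$. Let $K\subset\{t\ge0\}\setminus\mathcal O$ be the projection of $\supp u'$ to $\mathcal N$. By Section~\ref{modes}, it suffices to show that $K$ does not meet $I^-(\mathcal O)$.

Suppose that $(t_2,x_2)\in K\cap I^-(\mathcal O)$. There are $x_*\in V$ and $t_3<t_1$ with $t_2+\dist(x_2,x_*)<t_3$. The set $B=\{\dist(\cdot,x_*)\le t_3\}$ is compact. Choose $\varrho>0$ so small that $\dist(\cdot,x_*)>\varrho$ outside $V$, and that $\dist(\cdot,x')$ is smooth near $x$ whenever $x\in B$ and $\dist(x,x')=\varrho$. For such $x$ and $x'$ consider
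\[
e=X\big(t+\dist(\cdot,x')\big)=1+(d\dist(\cdot,x')-\omega)(v).
\]
By the triangle inequality $e\ge0$, and $e$ vanishes in the direction $\theta'$ of the minimizing geodesic towards $x'$. Hence $e=1-\cos(\theta-\theta')$. These geodesics lift to trajectories of $X$, so $X(\theta-\theta')=0$ where $\theta=\theta'$. Therefore
\begin{equation}\label{Xe}
|Xe|\le C_1e\quad\text{over }x,
\end{equation}
with $C_1$ independent of $x$ and $x'$, by compactness. Choose $\Lambda>0$ so large that $\Lambda F^2>C_1F+|XF|$ over $B$. Then choose $\epsilon>0$ so small that
\[
\epsilon\Lambda e^{\Lambda t_3}<\tfrac12,\qquad\epsilon e^{\Lambda t_3}<t_3-t_2-\dist(x_2,x_*).
\]

The function $\phi_0=t+\dist(x,x_*)-\epsilon e^{\Lambda t}$ attains its minimum over the compact set $K\cap\{t+\dist(x,x_*)\le t_3\}$ at some point $p_0=(t_0,x_0)$. Comparing with $(t_2,x_2)$, we see that $t_0+\dist(x_0,x_*)<t_3$. So $p_0$ is a local minimum of $\phi_0$ on $K$. Moreover $t_0<t_1$, and hence $x_0\in B\setminus V$.

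Let $x'$ be the point with $\dist(x_0,x')=\varrho$ on a minimizing geodesic from $x_0$ to $x_*$. Define
\[
\phi=t+\dist(x,x')+\dist(x',x_*)-\epsilon e^{\Lambda t}-\phi_0(p_0).
\]
This function is smooth near $p_0$, vanishes at $p_0$, and satisfies $\phi\ge\phi_0-\phi_0(p_0)$. Thus $u'=0$ near $p_0$ where $\phi<0$.

Write $\epsilon_0=\epsilon\Lambda e^{\Lambda t_0}<1/2$. At $p_0$ we have $\p_t\phi=1-\epsilon_0>0$ and $X\phi=e-\epsilon_0F$. Since $e$ ranges over $[0,2]$ and $0<F<2$, the function $X\phi$ takes both signs, so $d\phi$ is spacelike. Where $X\phi=0$, inequality \eqref{Xe} gives
\[
X^2\phi=Xe-\epsilon_0XF-\epsilon_0\Lambda F^2\le\epsilon_0\big(C_1F+|XF|-\Lambda F^2\big)<0 .
\]
By Theorem~\ref{t3}, $u'$ has degree at most $m-1$ near $p_0$. By its definition it then vanishes there, which contradicts $p_0\in K$.\qed

\subsection{Proofs of Theorem~\ref{t1} and Corollary~\ref{cor}}

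After a translation in $t$ we may assume that $\alpha=0$ for $t<0$. Define $u$ as above. In both cases of Theorem~\ref{t1}, $\alpha$ integrates to zero over every maximal null geodesic of $\mathcal N$. In case (ii) this follows by summing over the components of its intersection with $\mathcal M$. So $u$ is supported over $J^+(\supp\alpha)\cap J^-(\supp\alpha)$, which is compact by global hyperbolicity.

In case (i), $u$ therefore vanishes over $\R\times V$ for some non-empty open set $V$. In case (ii), the same summation shows that $u=0$ outside $\mathcal M$, and we take $V=N\setminus M$. As $N$ is connected, $I^-(\R\times V)=\mathcal N$. The proof of Theorem~\ref{t2} with $t_1=\infty$ shows that $u$ has degree at most $m-1$ everywhere. Section~\ref{modes} gives \eqref{gauge} with the stated supports.

For Corollary~\ref{cor}, note that each $\R\times N'$ is closed in $\mathcal N$. It is therefore a stationary globally hyperbolic spacetime with non-compact Cauchy surface $N'$. Its maximal null geodesics are maximal null geodesics of $\mathcal N$, and compactly supported functions restrict to compactly supported functions. Theorem~\ref{t1}(i) applies to each restriction.\qed

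\medskip
We close with two examples that are not covered by the hypotheses of \cite{FIO}.

\begin{example}\label{ex1}
Let $M$ be the round sphere $S^2$ with a small open disc removed, and let $\g=-dt^2+h$. Every odd function on $S^2$ that is supported in the interior of $M$ integrates to zero over all maximal geodesics of $M$. So the geodesic ray transform has an infinite dimensional kernel. There are also trapped geodesics and conjugate points. By Theorem~\ref{t1}(ii), the light ray transform on $\R\times M$ is nevertheless injective up to gauge. This remains true for any other smooth metric $h$, and after adding any $\omega$ with $|\omega|_h<1$ as in \eqref{metric}.
\end{example}

\begin{example}
Let $\g=-c(x)^2dt^2+|dx|^2$ on $\R\times\R^n$, $n\ge3$. Suppose that $c$ is smooth, positive and bounded, and depends only on $x_1$ and $x_2^2+\dots+x_n^2$. For each plane $N'$ containing the $x_1$-axis, $\R\times N'$ is the fixed point set of an isometry, hence totally geodesic. By Corollary~\ref{cor}, the light ray transform is injective on $C_c^\infty(\R^{1+n})$. This includes all bounded radial speeds, with no Herglotz condition.
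\end{example}

\end{document}
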